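# Onsager's conjecture at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the unforced incompressible Euler equations, in every dimension $n\ge2$, that belong to $C^{1/3}$, satisfy the local energy inequality, and dissipate energy at a constant rate. In two dimensions, every bounded function is the local dissipation of a $C^{1/3}$ solution, and energy-conserving solutions satisfy an h-principle in $C^\alpha$ for every $\alpha<1/2$. The usual oscillatory perturbations are replaced by a gas of vortices steered by exponentially small forces.

## 1. Introduction

Let $v$ be a continuous weak solution of
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0$$
on $\mathbb T^n\times[0,T]$, where $\mathbb T=\mathbb R/\mathbb Z$. Its local energy dissipation is
$$\mathcal D[v]=-\partial_t\tfrac{|v|^2}2-\operatorname{div}\big((\tfrac{|v|^2}2+p)v\big).$$
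The local energy inequality is the condition $\mathcal D[v]\ge0$.

**Previous results.**

- Energy is conserved in $C^\alpha$ for $\alpha>1/3$ (Constantin–E–Titi [8]), and even when the modulus of continuity is $o(|h|^{1/3})$ [5].
- Conservation fails for every $\alpha<1/3$ (Isett [17]; Giri–Radu [16] for $n=2$). Buckmaster, De Lellis, Székelyhidi and Vicol [3] obtained every smooth positive energy profile in this range.
- The closest approach to the endpoint is Isett's modulus $|h|^{1/3-o(1)}$ [18], which leaves the endpoint open.
- With the local energy inequality, the best Hölder range was $\alpha<1/7$ (De Lellis–Kwon [11], after Isett [19]). Giri, Kwon and Novack [15] reached the Besov spaces $B^s_{3,\infty}$ with $s<1/3$.
- Above $1/3$, flexibility up to $C^{1/2-}$ was known with an external force [4]. Coiculescu [6] proved unforced non-uniqueness for a particular planar datum with vorticity in every $L^p$, $p<\infty$.

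**New results.**

**Theorem 1.** *Let $n\ge2$ and let $e:[0,T]\to(0,\infty)$ be Lipschitz. There is a weak solution $v\in C^{1/3}(\mathbb T^n\times[0,T])$ with*
$$\tfrac12\int|v(x,t)|^2dx=e(t),\qquad \mathcal D[v]=-e'(t).$$

**Theorem 2.** *For every $\mathcal D\in L^\infty(\mathbb T^2\times(0,T))$ there is a weak solution $v\in C^{1/3}(\mathbb T^2\times[0,T])$ with $\mathcal D[v]=\mathcal D$. Every smooth divergence-free field $\bar v$ with zero spatial mean is the weak limit, uniformly in time, of a uniformly bounded sequence of such solutions. If $\mathcal D=0$, the same holds with $C^\alpha$ in place of $C^{1/3}$, for any $\alpha<1/2$.*

For decreasing $e$, Theorem 1 settles both the endpoint case of Onsager's conjecture and its version with the local energy inequality. The regularity assumed of $e$ and $\mathcal D$ is necessary: the Duchon–Robert formula [14] gives $|\mathcal D[v]|\le C\sup_t[v]_{1/3}^3$. For $n\ge3$ our solutions depend on two space variables. We make no claim about vanishing viscosity.

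**Method.** We approximate a subsolution by many weak vortices and some very fast vortex dipoles. A dipole can park beside a weak vortex in an unstable relative equilibrium, and an exponentially small force then decides where it flies next. The flights transport momentum and energy, and a feedback rule uses them to follow the subsolution for all time. The remaining error is smaller than any prescribed negative power of the new Hölder norm. This allows an iteration with a fixed ratio of scales.

Several ideas come from elsewhere:

- steering through instability is the principle of Ott–Grebogi–Yorke [20];
- dipoles carry Reynolds stress in [2], and an externally driven vortex controls other vortices in [13];
- for the three-vortex problem see [1], and for desingularization by expansions see [10];
- subsolutions with an energy flux come from [19, 11], and Lemma 4 is a local variant of the gluing estimates in [17, 3].

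**Notation.** We identify $\mathbb R^2=\mathbb C$ and write $x^\perp=ix$, $\langle x\rangle=1+|x|$ and $\mathbb T_L=(\mathbb R/L\mathbb Z)^2$. The Green function $G$ satisfies $\Delta G=\delta_0-L^{-2}$ and $|\nabla^jG|\le C_j|x|^{-j}$ for $j\geq1$. Fix a radial mollifier $\eta$ supported in the unit disc, and put
$$\|f\|_{-s}=\sup_x\|\eta(\cdot-x)f\|_{H^{-s}}.$$
On symmetric tensors, $\mathcal L=\operatorname{curl}\operatorname{div}$. The *moments* of a distribution supported in a disc are its pairings with $1,x_1,x_2,|x|^2$. We fix $\beta\in(1/3,1/2)$ and write $[\cdot]_\beta$ for the spatial Hölder seminorm. **No constant below depends on $L$ or on time.**

## 2. The iteration

A *subsolution with dissipation $\mathcal D$* on $\mathbb T_L\times[0,\infty)$ is a tuple $(v,R,\kappa,\varphi)$ of bounded fields satisfying
$$\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p=0,\qquad D_t\kappa+R:\nabla v+\operatorname{div}\varphi=-\mathcal D .$$
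Here $D_t=\partial_t+v\cdot\nabla$, the tensor $R$ is symmetric, and $v$ is continuous, Lipschitz in $x$, divergence-free and of zero mean. The second equation is equivalent to
$$\partial_t\big(\tfrac{|v|^2}2+\kappa\big)+\operatorname{div}\big((\tfrac{|v|^2}2+\kappa+p)v+Rv+\varphi\big)=-\mathcal D.\tag{2.1}$$

**Proposition 3.** *For every $N\ge1$ there are $K\ge2$, $L_0$ and $\mathcal D_0>0$ with the following property. Suppose that $L\ge L_0$, $|\mathcal D|\le\mathcal D_0$, and that a subsolution satisfies $[v]_\beta,|R|,|\kappa|,|\varphi|\le1$. Then there is a subsolution $(u,R',0,\varphi')$ with the same dissipation such that*
$$|u-v|\le K,\qquad [u]_\beta\le K,\qquad |R'|\le K^{-2N},\qquad|\varphi'|\le K^{-3N}.$$
*Moreover, $L^{-2}|\int(u-v)\cdot\phi\,dx|\le K\|\nabla\phi\|_{C^2}$ at all times, for every divergence-free $\phi$.*

**Proof of Theorem 2.** Extend $\bar v$ smoothly, and $\mathcal D$ boundedly, so that both vanish for large $t$. Solve the momentum equation for a smooth $R$ and the transport equation for $\kappa$, with $\varphi=0$. This makes $v_0=\bar v$ a subsolution. Set
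$$a_j=a_0K^{-Nj},\qquad l_j=l_0K^{-(N+1)j/\beta},\qquad \alpha=\frac{\beta N}{N+1},$$
so that $a_j=a_0(l_j/l_0)^\alpha$.

At step $j$, rescale to $a_j^{-1}v_j(l_jx,l_jt/a_j)$. This divides $R$ and $\kappa$ by $a_j^2$, divides $\varphi$ by $a_j^3$, and multiplies $\mathcal D$ by $l_ja_j^{-3}$. For $\beta=2/5$ and $N=5$ we have $\alpha=1/3$, and $l_ja_j^{-3}$ is independent of $j$. If $\mathcal D=0$, any $\beta$ and $N$ are allowed.

Choose $a_0$ with $|R|,|\kappa|\le a_0^2$ and $|\varphi|\le a_0^3$, and then take $l_0$ small. Proposition 3 applies at step $0$, and its conclusion at step $j$ gives its hypothesis at step $j+1$. Hence
$$|v_{j+1}-v_j|\le Ka_j,\qquad [v_{j+1}-v_j]_\beta\le2Ka_jl_j^{-\beta}.$$
So $v_j\to v$ uniformly, the pressures converge in $L^2$, and (2.1) passes to the limit. Also
$$\sum_ja_j\min\{1,(|h|/l_j)^\beta\}\le C|h|^\alpha,$$
so $v\in L^\infty_tC^\alpha_x$. An Euler solution in this class belongs to $C^\alpha_{x,t}$ [7]. Finally, $|\int(v-\bar v)\cdot\phi|\le C_\phi a_0l_0$, and we may let $l_0\to0$ with $a_0$ fixed. ∎

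**Proof of Theorem 1.** It suffices to take $n=2$. Extend $e$ by a constant and put $c=\frac12\min e$ and $A=2\sqrt{e-c}$. For $\nu\in2\pi\mathbb N$, the fields
$$v_0=(A\sin\nu x_2,0),\qquad R_{12}=R_{21}=\frac{A'}\nu\cos\nu x_2,\qquad\varphi_2=-\frac{e'}{2\nu}\sin2\nu x_2,$$
with all other components zero, form a subsolution with $\mathcal D=-e'$ and energy $e-c$. For large $\nu$ we can run the iteration with $a_0$ arbitrarily small. The limit has zero mean and energy $e-c'$ for a constant $c'>0$. A Galilean transformation adds the missing $c'$. ∎

The rest of the paper proves Proposition 3.

## 3. Linear preliminaries

**Local inverses.** The Bogovskii operator inverts the divergence on mean-zero distributions supported in a disc. It keeps supports in the disc and gains one derivative in $H^s$, $s\in\mathbb R$, and in $L^p$, $1<p<\infty$ [9]. It has two consequences, with supports again kept in the disc.

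**(S1)** If $\int f=0$ and $\int x^\perp\cdot f=0$, then $f=\operatorname{div}\vartheta$ with $\vartheta$ symmetric and one derivative smoother than $f$.

Indeed, solve $f=\operatorname{div}A$ and $A_{21}-A_{12}=\operatorname{div}c$, and add to $A$ the matrix with rows $\nabla^\perp c_1,\nabla^\perp c_2$.

**(S2)** If $\nu$ has zero moments, then $\nu=\mathcal L\vartheta$ with $\vartheta$ two derivatives smoother than $\nu$.

For this, solve $\nu=\operatorname{curl}f$ and apply (S1). We also note that
$$\int\vartheta:\nabla\nabla^\perp\psi=\int\psi\,\mathcal L\vartheta.\tag{3.1}$$

**Pressure bound (P).** Let $-\Delta p=\operatorname{div}\operatorname{div}\mathsf T$ and $0\le\tau<\tau'<1$. If the local $H^{-s}$ norm of $\mathsf T$ near each $x$ is at most $\langle x-x_0\rangle^\tau$, then that of $p-(\eta*p)(x_0)$ is at most $C\langle x-x_0\rangle^{\tau'}$.

To see this, split $\mathsf T$ at distance $4\langle x-x_0\rangle$ from $x_0$. Use local elliptic regularity and the bound on $\nabla^2G$ for the inner part, and the bound on $\nabla^3G$ for the outer part.

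**Smoothing the subsolution.** Let $\bar v=\eta*v$ and $v'=v(y)-\bar v(x)$, and let $\mathbb E$ denote integration against $\eta(x-y)dy$. Mollifying the momentum equation and (2.1) gives a subsolution with velocity $\bar v$ and errors
$$\mathbb E(R+v'\otimes v'),\qquad \mathbb E(\kappa+\tfrac12|v'|^2),\qquad \mathbb E\big((\tfrac12|v'|^2+\kappa+p-\mathbb Ep)v'+Rv'+\varphi\big).$$
These are bounded by (P), applied with $\mathsf T=(v-v(x_0))^{\otimes2}+R$ and $\tau=2\beta$. Both $\mathcal D-\eta*\mathcal D$ and $v-\bar v$ are divergences of uniformly bounded fields. We may therefore keep the dissipation $\mathcal D$ and replace $v$ by $\bar v$.

From now on, $[v]_\beta\le1$, the fields $\kappa,\varphi$ are bounded, and $\nabla v$, $R$ and $D_t\nabla v=-\nabla^2p-\nabla\operatorname{div}R-(\nabla v)^2$ are bounded with all their spatial derivatives.

For a symmetric tensor $\Theta$, let $w[\Theta]$ be the Leray projection of $\operatorname{div}\Theta$.

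**Lemma 4.** *There are time-dependent linear operators $\mathcal B,\mathcal B'$, uniformly bounded for $\|\cdot\|_{-2}$, such that, with $w=w[\Theta]$,*
$$\mathcal L\mathcal B\Theta=[v\cdot\nabla,\mathcal L]\Theta+w\cdot\nabla\operatorname{curl}v,\tag{3.2}$$
$$\operatorname{div}\mathcal B'\Theta=\mathcal B\Theta:\nabla v-\Theta:D_t\nabla v+w\cdot\operatorname{div}R.\tag{3.3}$$

*Proof.* By a partition of unity, it suffices to treat $\Theta$ supported in the unit disc $B_1$ and to obtain outputs that are $O(|x|^{2\beta-3})$ outside $B_3$. These tails are summable because $\beta<1/2$. After a Galilean change, $v(0)=0$ at the time considered. Outside $B_2$ we have $|\nabla^jw|\le C|x|^{-3-j}$.

The tensor $\mathsf B=v\otimes w+w\otimes v-v\cdot\nabla\Theta$ solves (3.2) and has the required decay. Take $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. By (3.2), $\mathcal L(\chi\mathsf B)$ is bounded in $H^{-4}$. Use (S2) to replace $\chi\mathsf B$ by an $H^{-2}$ tensor with the same image under $\mathcal L$. This defines $\mathcal B\Theta$.

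By (3.1) and integration by parts, the right side of (3.3) has integral
$$\int w\cdot(v\cdot\nabla v+\partial_tv+\operatorname{div}R)=0.$$
Outside $B_3$ it equals $\operatorname{div}(\mathsf Tw)-\mathsf T:\nabla w$, where $\mathsf T=v\otimes v+\frac12|v|^2I+R=O(|x|^{2\beta})$. After subtracting $\operatorname{div}((1-\chi)\mathsf Tw)$, the part outside $B_3$ is a function $f=O(|x|^{2\beta-4})$.

Extend $f$ by zero outside the fundamental square. The field $-x\int_1^\infty f(sx)s\,ds$ has the required decay, and its divergence is $f-(\int f)\delta_0$. What remains is supported in $\overline{B_3}$, has zero mean and is bounded in $H^{-3}$. Apply the Bogovskii operator to it. ∎

## 4. From point vortices to subsolutions

Consider points $z_i\in\mathbb T_L$ with circulations $\Gamma_i$, grouped into *molecules* $m$. Each molecule has two *weak vortices* of circulation $\Gamma>0$ and a *dipole* with circulations $\pm\gamma$. Put
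$$\Omega=L^{-2}\sum_i\Gamma_i,\qquad V_i(z)=\sum_{j\ne i}\Gamma_j\nabla^\perp G(z_i-z_j),\qquad U=\sum_j\Gamma_j\mathcal K(\cdot-z_j),$$
where $\mathcal K=\eta*\nabla^\perp G$. By the mean value property, $V_i-U(z_i)$ involves only vortices within distance $1$ of $z_i$. We measure displacements, modulo translations, by
$$\|\xi\|_z=\sup_{i,j}|\xi_i-\xi_j|\,\langle z_i-z_j\rangle^{-\beta}.$$
Bounds on derivatives in $z$ always refer to this seminorm.

Let $d$ be small. A configuration is *admissible* with constant $A$ if:

- **(A1)** each unit disc contains at most $A$ vortices, all mutual distances exceed $d/A$, and each molecule has diameter in $[1/A,A]$;
- **(A2)** $|\nabla U|\le A$ and $\|(U(z_i))_i\|_z\le A$;
- **(A3)** on each molecule, $(dV_i)_{i\in m}$ has distance at least $1/A$ from the infinitesimal rigid motions.

In this section constants may depend on $A,\Gamma,\gamma$.

**Lemma 5.** *At an admissible configuration, all derivatives of $z\mapsto(U(z_i))_i$ are bounded with values in $\|\cdot\|_z$. For $l\ge1$ and bounded $x$, all derivatives of $z\mapsto\nabla^lU(z_i+x)$ are bounded uniformly in $i$. Condition (A2) persists, with constant $2A$, under displacements that are small in $\|\cdot\|_z$.*

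*Proof.* The $j$th derivative of $\nabla^lU(z_i+x)$ is bounded by $C\sum_n\langle z_i-z_n\rangle^{-1-l-j(1-\beta)}$. This is uniformly finite when $j+l\ge2$. The cases with $j=0$ and $l\le1$ are (A2). It remains to bound
$$T_i=\sum_n\Gamma_n\nabla\mathcal K(z_i-z_n)(\xi_i-\xi_n),\qquad\|\xi\|_z\le1.$$
Given $i,i'$, put $r=\langle z_i-z_{i'}\rangle$ and $\mathcal K_r=\eta_r*\mathcal K$, where $\eta_r=r^{-2}\eta(\cdot/r)$. The kernel $\mathcal K-\mathcal K_r$ is supported in $B_{2r}$ and contributes $O(r^\beta)$ to $T_i$ and to $T_{i'}$. The contribution of $\mathcal K_r$ to $T_i-T_{i'}$ is
$$\sum_n\Gamma_n[\nabla\mathcal K_r(z_i-z_n)-\nabla\mathcal K_r(z_{i'}-z_n)](\xi_i-\xi_n)+(\eta_r*\nabla U)(z_{i'})(\xi_i-\xi_{i'}),$$
which is also $O(r^\beta)$. The bound for $(j,l)=(1,1)$ holds at any point of the torus that is displaced together with its nearest vortex. Persistence now follows by a continuity argument. ∎

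Let $z_m,V_m$ refer to a fixed weak vortex of $m$. For a family of additional velocities $c=(c_i)$, define
$$(\mathcal M_0c)_m=\sum_{i\in m}\Gamma_i\,c_i^\perp\cdot\big(e_1,\ e_2,\ (z_i-z_m)^\perp,\ d(V_i-V_m)\big)\in\mathbb R^4.$$
Up to sign, these are the force, torque and scaled power exerted on $m$. By (A1) and (A3), $\mathcal M_0$ has a right inverse bounded independently of $d$.

**Lemma 6.** *Given an integer $N_1\ge10$, there is $m_0$ such that the following holds for $\epsilon=d^{m_0}$ and small $d$. Let $|\mathcal D|\le\epsilon^{N_1}$, and let $\pi_m(x,t)$ be a given partition of unity with supports of diameter at most $A$. To each admissible $z$ one can assign, compatibly with translations:*

- *patches $P_i$ with area $\pi\epsilon^2$ and centroid $z_i$, whose rescaled shapes differ from the unit disc by $O(\epsilon)$ in $C^3$, with $z$-derivatives $O(\epsilon)$;*
- *a vector field $V^\epsilon(z,t)$ such that $V^\epsilon-V$ and its $z$-derivative are $O(d^{10})$;*
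- *linear maps $\Pi(z)$, with $z$-derivative $O(d^{-C})$, such that $|\Pi c-c|_\infty\le C|\mathcal M_0c|_\infty+d|c|_\infty$.*

*Let $u[z]$ be the mean-zero velocity with vorticity $\sum_i\Gamma_i(\pi\epsilon^2)^{-1}1_{P_i}-\Omega$. Suppose $z(t)$ is an admissible solution of*
$$\dot z=V^\epsilon(z,t)+\Pi(z)c(t),\qquad|c|_\infty\le\epsilon^{N_1},\tag{4.1}$$
*and each $\pi_m$ is supported within distance $A$ of its molecule. Then $u[z(t)]$ is the velocity of a subsolution with dissipation $\mathcal D$, with $\kappa=0$ and $|R'|,|\varphi'|\le\epsilon^{N_1-7}$. Also $|\nabla u|\le C\epsilon^{-2}$.*

*Proof.* **Shapes.** Let $h(\theta)$ be small and real, with no Fourier modes $|j|\le1$. Let $\Xi(h)$ be the curve $\sqrt{1+h}\,e^{i\theta}$, translated so that the region it bounds has centroid $0$. This region has area $\pi$. Take $\partial P_i=z_i+\epsilon\Xi_i$ with $\Xi_i=\Xi(h_i)$. On $\partial P_i$, the stream function equals, up to a constant,
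$$\Gamma_i\mathcal S(h_i)+\epsilon V_i\cdot\Xi_i^\perp+\epsilon^2Q_i(z,h,\epsilon),$$
where $\mathcal S(h)$ is the boundary value of the planar stream function of the rescaled patch with unit circulation.

The map $\mathcal S$ is smooth near $0$ from $C^{j+2}$ to $C^j$, modulo constants. Indeed, $\partial_\theta\mathcal S$ is a contour integral with kernel $\log|\Xi(\theta)-\Xi(\theta')|$, which is $\log|e^{i\theta}-e^{i\theta'}|$ plus a function depending smoothly on $h$. The function $\mathcal S(0)$ is constant, and
$$\mathcal S'(0)e^{ij\theta}=\frac1{4\pi}\Big(1-\frac1{|j|}\Big)e^{ij\theta}.$$

Call a function *tame* if each of its derivatives, including the zeroth, is bounded by a power of $1/d$, uniformly in $i$. The function $Q_i$ is tame for $|\epsilon|\le d/(10A)$. Its point-vortex part is covered by Lemma 5. For the rest, the velocity of a patch differs from that of a point vortex at its centroid by $O(\epsilon^2|x-z_n|^{-3})$, which is summable over $n$.

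**Expansion.** Let $h=h(z)$ and $\dot z=V+\mathsf b(z)/\epsilon+c$. The normal velocity of $\partial P_i$ relative to the fluid, times arclength, is $\mathcal E_i\,d\theta$, where
$$\mathcal E_i=\partial_\theta\big[\Gamma_i\mathcal S(h_i)-(\mathsf b_i+\epsilon c_i)\cdot\Xi_i^\perp+\epsilon^2Q_i\big]-\epsilon\,\partial_z\Xi_i[\epsilon V+\mathsf b+\epsilon c]\cdot\partial_\theta\Xi_i^\perp.$$
It has zero mean, because the area is fixed.

First set $c=0$. At $\epsilon=0$, the linearization in $(h_i,\mathsf b_i)$ is an isomorphism onto smooth mean-zero functions: $\mathsf b_i$ supplies the modes $\pm1$, and $h_i$ supplies the others. So $\mathcal E=0$ can be solved recursively by power series in $\epsilon$, starting at order $\epsilon^2$. The coefficients are tame, because by Lemma 5 differentiation along $V$ preserves tameness. Truncate at order $N_1$ and take $m_0$ large. Then $\mathcal E_i$ and its $z$-derivative are $O(\epsilon^{N_1})$ in $C^1$.

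**Balance.** Now restore $c$. Let $f_i=1_{P_i}\nabla g_i$, where $g_i$ is harmonic in $P_i$ and $\partial_\theta g_i=-\Gamma_i(\pi\epsilon^2)^{-1}\mathcal E_i$ on the boundary. The vorticity equation holds with right side $\operatorname{curl}\sum f_i$, and on $P_i$
$$f_i=-\Gamma_i(\pi\epsilon^2)^{-1}c_i^\perp+O(\epsilon^{1/2}|c|_\infty)+O(\epsilon^{N_1-3}).$$
For $f_m=\sum_{i\in m}f_i$ we impose the exact conditions
$$\int f_m=0,\qquad\int(x-z_m)^\perp\cdot f_m=0,\qquad d\int f_m\cdot(u-V_m)=-d\int\pi_m\mathcal D.\tag{4.2}$$
The planar self-induced velocity of a patch has zero mean on the patch. So the mean of $u$ on $P_i$ is $V_i+O(\epsilon^{1/2})$, and (4.2) is a linear system
$$\mathcal Mc=O(\epsilon^{N_1-2}),\qquad\mathcal M=\mathcal M_0+O(\epsilon^{1/2}).$$
Let $\mathcal M_0^+$ be the least-norm right inverse of $\mathcal M_0$, and put $\mathcal M^+=\mathcal M_0^+(\mathcal M\mathcal M_0^+)^{-1}$. Let $c^0$ be the solution given by $\mathcal M^+$. Define
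$$V^\epsilon=V+\mathsf b/\epsilon+c^0,\qquad\Pi=I-\mathcal M^+\mathcal M.$$

Along (4.1), the conditions (4.2) hold and $|f_m|\le C\epsilon^{N_1-4}$. By (S1), $f_m=-\operatorname{div}R'_m$ with $R'_m$ symmetric, locally supported and of the same size. The patches have uniformly smooth rescaled boundaries, so $|\nabla u|\le C\epsilon^{-2}$. By (4.2), the function $R'_m:\nabla u+\pi_m\mathcal D$ has zero integral. It therefore equals $-\operatorname{div}\varphi'_m$ for a locally supported $\varphi'_m=O(\epsilon^{N_1-6})$. Sum over $m$. ∎

## 5. Steering the dipoles

### 5.1 A dipole and one weak vortex

Put $k=\Gamma/\gamma\ll1$ and $g=\gamma/2\pi$. Write the positions of the dipole and of a weak vortex $a$ as
$$z_\pm=z_*\pm i\lambda,\qquad z_a=z_*+\lambda\zeta,\qquad\lambda=\ell e^{i\theta},\qquad\zeta=\zeta_1+i\zeta_2.$$
In the time $ds=g\,dt/\ell^2$, the planar three-vortex equations are
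$$\zeta'=F(\zeta):=\frac{2(1+k\zeta_2)}{1+\bar\zeta^2}-\frac12,\qquad\frac{\lambda'}\lambda=\frac{ik}{1+\bar\zeta^2}.\tag{5.1}$$
They conserve
$$\mathcal I=\frac{\log(1+k\zeta_2)}k+2\log\frac{|\zeta-i|}{|\zeta+i|},\qquad\mathsf e=\log\frac\ell d-k\log\frac{|\zeta-i|}{|\zeta+i|},\qquad y_a=z_a+\frac{2i\lambda}k.$$
The Hamiltonian $-\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log|z_i-z_j|$ of the triple is a constant plus $E:=\gamma^2\mathsf e/2\pi$. Far from $a$, the dipole moves with velocity $ge^{i\theta}/2\ell$.

The points $\sqrt3$ (*front*) and $-\sqrt3$ (*rear*) are saddles of $F$, with eigenvalues $\pm\Lambda$, $\Lambda=\sqrt3/4$. At both of them $\theta'=k/4$. The real axis is invariant. It is stable at the front saddle and unstable at the rear saddle.

For $k=0$, the rest of the set $\{\mathcal I=0\}$ is the oval $|\zeta|^2+1=2\zeta_2\coth(\zeta_2/2)$. This is a regular level curve of $\mathcal I/\zeta_2$, so it persists for small $k$. Its upper arc is an orbit from the front saddle to the rear saddle.

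Near each saddle choose Morse coordinates $(\mathsf u,\mathsf s)$ with $\mathcal I=\pm\mathsf{us}$, where $\mathsf u$ is the unstable coordinate. Fix small absolute constants $\varrho'\ll\varrho$. A dipole is *parked at $a$* if $\zeta$ is within $\varrho$ of a saddle. If no dipole is parked at $a$, set $y_a=z_a$.

### 5.2 One round

The *centre* $Y_m$ of a molecule is the midpoint of the points $y_a$ of its two weak vortices, and its *length* $l_m$ is their distance. Fix constants $A_0,A_1,R_0$. Then take $\sigma$ small, $\gamma$ large and $d$ small, in that order. Assume the following at time $t_0$.

**(H)** The centres are $1/A_0$-separated, $l_m\in[\sigma,3\sigma]$, and the weak vortices alone satisfy (A2) with constant $A_0$. The dipoles are parked at distinct weak vortices, each within $2R_0$ of its own centre, and $|E_m|\le A_1$.

Near a weak vortex $z_a$, the velocity induced by the other weak vortices is a rigid motion plus $S\,\overline{(x-z_a)}$, to first order. The partner in the same molecule dominates this strain. Hence $|S|\asymp\Gamma\sigma^{-2}$, and in particular $S$ is bounded away from $0$.

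The state is *ready* if the solution of (4.1) with $c=0$ keeps every dipole parked for a time $2d^{3/2}$. A *round* has duration $\tau=20R_0d/\gamma$. In a round, each dipole is given one of three tasks:

- *stay* where it is;
- *turn* from the front saddle to the rear saddle;
- *fly* from the rear saddle at $a$ to the front saddle at an unoccupied weak vortex $b$.

Flight segments must have length at most $R_0$, be at least $1$ apart, and be *clear*, meaning that all other weak vortices are at least $\sigma/10$ away. We also require that a molecule hosts no foreign dipole unless its own dipole is parked at one of its weak vortices.

**Lemma 7.** *From a ready state satisfying (H), all the tasks can be carried out by a control with $|c|_\infty\le\exp(-d^{-1/3})$. The solution stays admissible, with a constant independent of $d$, and is ready at time $t_0+\tau$. For a flight, put $\mathbf n=(y_b-y_a)/|y_b-y_a|$. Then the increments over the round are*
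$$\Delta y_b=\int U(z_b)dt+\frac{2d}ki\mathbf n+O(d),\qquad\Delta y_a=\int U(z_a)dt-\frac{2d}ki\mathbf n+O(d),$$
$$\Delta E=-\frac{2d}k\,\Gamma\,\mathbf n\cdot(W_b-W_a)+O(d),\tag{5.2}$$
*where $W$ is the point-vortex velocity of the system of weak vortices. For all other weak vortices and dipoles, the same formulas hold without the terms containing $\mathbf n$. The constants in these $O(d)$ terms are independent of $\gamma$.*

*Proof.* In Steps 1–4, the symbols $O$ and $o$ refer to $d\to0$ and may depend on $\sigma,\gamma$. They are uniform over all dipoles.

**Step 1: a priori estimates.** In every region used below, $d/2<\ell<2d$ and $|\zeta\pm i|>1/2$, and each dipole stays near its host or its flight segment.

The quantity $z_a+2i\lambda/k$ is unaffected by the forces inside a triple. Hence, during a round, the weak vortices move by $O(d)$ in $\|\cdot\|_z$. By Lemma 5, (A1) and (A2) persist, and each strain $S$ changes by $o(1)$.

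To check (A3), suppose that $(d(V_i-U(z_m)))_{i\in m}$ approaches a rigid motion along a sequence $d\to0$. On the dipole, these vectors are bounded away from zero. There are two cases.

- If the dipole is at distance $\gg d$ from both its own weak vortices, the limit vanishes at those two points. The rigid motion is then zero, a contradiction.
- Otherwise, three of the four points merge and have the same limiting velocity. The circulation-weighted sum of these velocities is zero, while the total circulation is $\Gamma\ne0$. So the common velocity is zero, again a contradiction.

For bounded $\zeta$, the full equations read
$$\zeta'=F(\zeta)+\frac2g\zeta_1S\bar\lambda^2+o(d^2),\qquad\frac{\lambda'}\lambda=\frac{ik}{1+\bar\zeta^2}+O(d^2).\tag{5.3}$$
For large $\zeta$, the error in $\zeta'=F(\zeta)$ is $O(d^2|\zeta|)$, provided the dipole stays away from the other weak vortices. The quantity $\mathsf e$ changes by $O(d)$ in a round, so $\ell/d$ stays close to $1$. Near a saddle,
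$$\mathsf u'=\Lambda_1\mathsf u+O(d^2),\qquad\mathsf s'=-\Lambda_2\mathsf s+O(d^2),\qquad\Lambda_1,\Lambda_2\in[\Lambda/2,2\Lambda].\tag{5.4}$$

**Step 2: prescribing the unstable coordinates.** Let $t_1=t_0+d^{3/2}$. In this step use the common clock $s=g(t-t_0)/d^2$, in which $t_1$ becomes $s_1=gd^{-1/2}$. Use the coordinates $(\mathsf u_m,\mathsf s_m,\mathsf e_m,\theta_m)$ with the supremum norm, and $y$ with $\|\cdot\|_z$.

By (5.1) and Lemmas 5 and 6, the uncontrolled vector field is
$$\mathsf A:=(\Lambda\mathsf u,-\Lambda\mathsf s,0,0,0)$$
plus a term with Lipschitz constant $C(\varrho+k+\sup|\mathsf e_m|)+o(1)$, where $C$ is absolute.

For each $m$ we construct a displacement $c^{(m)}=O(d)$ of the vortices of $m$. If its dipole is parked at its own molecule, take $c^{(m)}=\partial z/\partial\mathsf u_m$. Otherwise, add to this vector a translation of the triple that keeps the host fixed. Then cancel the resulting force and torque by $O(d)$ displacements of the two unoccupied weak vortices of $m$.

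In both cases $c^{(m)}$ increases $\mathsf u_m$ at unit rate, fixes the other dipole coordinates, and changes $y$ by $O(d)$. Since it fixes $\mathsf e_m$, it does no work against the internal velocities of the triple. Therefore $\mathcal M_0c^{(m)}=O(d^2)$.

Apply the control $c=gd^{-2}1_{[0,1]}(s)\sum_m\alpha_mc^{(m)}$. By Lemma 6, it adds $1_{[0,1]}(\alpha\,\partial_{\mathsf u}+O(d|\alpha|))$ to the equations. The difference $Z$ from the uncontrolled orbit solves
$$Z'=\mathsf AZ+1_{[0,1]}\alpha\,\partial_{\mathsf u}+\mathsf N,\qquad Z(0)=0,$$
where $\mathsf N$ collects the remaining terms.

Prescribe $Z_{\mathsf u}(s_1)$. For given $\mathsf N$, integrate the $\mathsf u$-component backward and the other components forward. The condition $Z_{\mathsf u}(0)=0$ then determines $\alpha$. This solution operator is bounded, independently of $s_1$, for the norm
$$\sup_se^{\Lambda(s_1-s)/2}|Z(s)|+e^{\Lambda s_1/2}|\alpha|,$$
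with the same weight on $\mathsf N$. In this norm $\mathsf N$ has a small Lipschitz constant. Here the $O(d^{-C})$ derivative of $\Pi$ is harmless, because it is multiplied by the exponentially small $\alpha$.

Fix a small $\mathsf p_*>0$ independent of $d$. By the contraction principle, for every $\mathsf p=(\mathsf p_m)$ with $|\mathsf p_m|\le\mathsf p_*$ there is an orbit, continuous in $\mathsf p$, with
$$\mathsf u_m(t_1)=\mathsf p_m,\qquad|Z(s)|\le C\mathsf p_*e^{-\Lambda(s_1-s)/2},\qquad|c|_\infty\le e^{-d^{-1/3}}.\tag{5.5}$$
We used that $\mathsf u,\mathsf s=O(d^2)$ on the uncontrolled orbit for $s\in[s_1/2,s_1]$, by readiness and (5.4). On the new orbit, (5.4) gives $\mathsf s_m(t_1)=O(d^2)$. After $t_1$ we set $c=0$.

**Step 3: the three tasks.** For each dipole we choose an interval $J_m$ of values of $\mathsf p_m$, an open *tube*, and two open *failure sets* $\mathcal F_m^\pm$. As long as all dipoles remain in their tubes, the following will hold.

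1. No orbit meets both $\mathcal F_m^+$ and $\mathcal F_m^-$.
2. At one endpoint of $J_m$ the orbit avoids $\mathcal F_m^-$, and at the other it avoids $\mathcal F_m^+$, whatever the other parameters are.
3. An orbit avoiding both failure sets stays away from the boundary of its tube, completes its task, and then remains parked.

*Stay.* Take $J_m=[-\mathsf p_*,\mathsf p_*]$. The tube is the box $|\mathsf u|,|\mathsf s|<\varrho'$, and $\mathcal F_m^\pm=\{\pm\mathsf u>\varrho'/2\}$. The three properties follow from (5.4).

*Turn.* Let $\mathsf u>0$ describe the upper arc near the front saddle. The tube is a thin neighbourhood of this arc together with the box at the rear saddle. The failure sets are those of that box. For $\mathsf p_m$ in a fixed compact subset of $(0,\mathsf p_*]$, the orbit follows the arc into the box. This gives properties 1 and 3.

For property 2 we compute a Melnikov integral. By (5.5), $\mathcal I=O(d^4)$ at the fast time $s_1-C\log(1/d)$, if $C$ is large. Integrate $\mathcal I'$ from that time using (5.3). The gradient $\nabla\mathcal I$ decays exponentially at both ends of the arc. So when the orbit is close to the rear saddle, $\mathcal I$ equals
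$$\frac2g\operatorname{Re}\big(S\bar\lambda_0^2M_k\big),\qquad M_k=\int_{\mathbb R}\zeta_1\,\overline{\nabla\mathcal I}\,\big(\bar\lambda/\bar\lambda_0\big)^2ds,\tag{5.6}$$
up to an arbitrarily small multiple of $d^2$. Here the integral is along the unperturbed arc, and $\lambda_0$ is the value of $\lambda$ at its top.

For $k=0$, $\lambda$ is constant and $\nabla\mathcal I=-2i\zeta'$. Thus $M_0=2\int\zeta_1\,d\zeta_2$, which is the area of the oval. By dominated convergence, $M_k\ne0$ for small $k$.

Since $\theta'=k/4$ at the saddle, (5.5) gives
$$\arg\lambda_0=\theta^{\rm free}(t_1)+\Phi(\mathsf p_m)+O(\mathsf p_*)+o(1).\tag{5.7}$$
Here $\theta^{\rm free}$ belongs to the uncontrolled orbit, and $\Phi$ is a continuous function, determined by (5.1), that tends to infinity as $\mathsf p_m\downarrow0$. We can therefore choose $J_m$, inside a fixed compact subset of $(0,\mathsf p_*]$, so that (5.6) has size comparable to $d^2$ and opposite signs at the two endpoints.

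At an endpoint, wait until $|\mathsf s|$ has fallen to a sufficiently small fixed value in the rear box. Then $|\mathsf u|=|\mathcal I/\mathsf s|$ dominates the error in (5.4), and $\mathsf u$ keeps its sign from then on. This is property 2.

*Fly.* Let $\mathsf u>0$ describe the half-line $\zeta<-\sqrt3$. Along it, $\zeta\to-\infty$ linearly in $s$ and $\theta'=O(|\zeta|^{-2})$. The dipole thus leaves $a$ along a ray, up to $o(1)$, and the angle of this ray has the form (5.7). Choose $J_m$ so that the nominal angle sweeps $[\arg\mathbf n-\eta_0,\arg\mathbf n+\eta_0]$, where $\mathsf p_*\ll\eta_0\ll\sigma/R_0$.

At time $t_*=t_1+2\pi d|y_b-y_a|/\gamma$ the dipole is about halfway. From then on, let $\zeta$ refer to $b$. The tube requires the dipole to be within $\sigma/20$ of the segment. For $t\ge t_*$ it also requires $\zeta_1>1$ and distance greater than $\sigma/4$ from $a$. In this part of the tube, $\zeta'=F(\zeta)+O(d)$. Define
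$$\mathcal F_m^\pm=\{t>t_*,\ \pm\zeta_2>\varrho'+C_1d\,\zeta_1\}.$$
We have $\operatorname{Im}F=4\zeta_1\zeta_2(1+k\zeta_2)|1+\zeta^2|^{-2}$. On the line $\pm\zeta_2=\varrho'+C_1d\zeta_1$, it follows that:

- for $1\le\zeta_1\le2$, $\pm\operatorname{Im}F$ is bounded below by a positive constant;
- for $\zeta_1\ge2$, $\pm\operatorname{Im}F\ge-o(d)$ and $\operatorname{Re}F\le-1/20$.

So both failure sets are forward invariant if $C_1$ is large. At the endpoints of $J_m$, the values of $\zeta_2(t_*)$ have opposite signs and size comparable to $1/d$. This gives properties 1 and 2.

Outside the failure sets, the dipole points at $b$, so it travels along the segment in the direction $\mathbf n+o(1)$. The coordinate $\zeta_1$ decreases until $|\zeta-\sqrt3|\le C\varrho'$, and it remains there because $F$ contracts along the real axis. The flight takes time $4\pi\ell|y_b-y_a|\gamma^{-1}(1+o(1))<\tau$. This gives property 3.

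**Step 4: simultaneous shooting.** Let $\mathcal O_m^\pm\subset\prod_jJ_j$ be the set of parameters whose orbit meets $\mathcal F_m^\pm$ before time $t_0+\tau+2d^{3/2}$ and before any dipole leaves its tube. These sets are relatively open, and $\mathcal O_m^+\cap\mathcal O_m^-=\emptyset$. By property 2, the continuous function
$$\operatorname{dist}\big(\mathsf p,(\mathcal O_m^+)^c\big)-\operatorname{dist}\big(\mathsf p,(\mathcal O_m^-)^c\big)$$
is nonnegative on one of the two $m$th faces and nonpositive on the other. The Poincaré–Miranda theorem gives a common zero of these functions. That parameter lies in none of the sets $\mathcal O_m^\pm$. By property 3, its orbit performs all the tasks and ends in a ready state.

**Step 5: increments.** For a flight, use the quantity $z_a+2i\lambda/k$ before $t_*$ and $z_b+2i\lambda/k$ after $t_*$. Each moves with velocity $U+O(1)$, with a constant independent of $\gamma$. The same is true of $z_b$ before $t_*$, of $z_a$ after $t_*$, and of every $y_j$ not involved in a flight. At $t_*$ we have $\lambda=\ell\mathbf n+o(d)$ and $\ell=d(1+O(\gamma^{-2}))$. This proves the position formulas.

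Let $H$ be the planar Hamiltonian of a dipole together with its one or two hosts. Let $u^{\rm ext}$ be the remaining velocity field. Differentiating $H$ pair by pair gives
$$\dot H=-\frac{\gamma^2}{2\pi}\,e^{i\theta}\cdot(\nabla u^{\rm ext})e^{i\theta}+O(\gamma).$$
The last term integrates to $O(d)$ over the round.

While the dipole is parked, $\dot\theta=gk(4\ell^2)^{-1}(1+o(1))$ outside a set of times of length $O(d^{3/2})$. There the first term oscillates, and its integral is $o(d)$. In flight the speed is $g(2\ell)^{-1}(1+o(1))$, so the first term integrates to
$$-2\gamma\ell\,\mathbf n\cdot\big(u^{\rm ext}(y_b)-u^{\rm ext}(y_a)\big)+o(d).$$
The mutual velocities of $a$ and $b$ are perpendicular to $\mathbf n$, and $|y_b-y_a|$ changes by $O(d)$. This proves the energy formula. ∎

## 6. Planning the motion

Choose $\Omega=O(1)$ so that $\rho:=\Omega+\operatorname{curl}v\ge1$ and $\Omega L^2\in4\Gamma\mathbb N$. We use $\Omega L^2/(2\Gamma)$ molecules and put
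$$\mu=2\Gamma\sum_m\delta_{Y_m}.$$
In this section time is frozen. A *pair rotation* turns two centres counterclockwise about their midpoint, by an angle at most $2\pi$. It preserves the moments of $\mu$.

**Lemma 8.** *Consider an $r$-separated configuration and $n\ge3$ of its points in a disc of radius $4$. Let $Y'$ be $n$ points in that disc with the same moments. For every $\eta_1>0$, at most $C(n,r,\eta_1)$ pair rotations of the chosen points bring them within $\eta_1$ of $Y'$. Throughout, these points stay in a disc of radius $C$, and the whole configuration stays $1/C$-separated.*

*Proof.* After centring, the configurations with the given moments form a sphere in $\{\sum Y_j=0\}\cong\mathbb C^{n-1}$. A pair rotation is generated by $i$ times the orthogonal projection onto $\mathbb C(e_j-e_l)$.

These rotations generate $U(n-1)$. Indeed, let $\mathcal V$ be a subspace and $e$ a vector neither in $\mathcal V$ nor orthogonal to it. Bracketing $i$ times the projection onto $\mathbb Ce$ with $\mathfrak u(\mathcal V)$ gives the off-diagonal block of $\mathfrak u(\mathcal V+\mathbb Ce)$, and this block together with $\mathfrak u(\mathcal V)$ generates the whole algebra. Now induct along the vectors $e_j-e_{j+1}$.

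Hence some word of pair rotations takes $Y$ to $Y'$. Also, some word applied to $Y$, viewed as a function of its angles, is somewhere a submersion onto the sphere. By analyticity it is a submersion at arbitrarily small positive angles. So rotations too small to cause a collision reach an open set arbitrarily close to $Y$.

Collisions, including those with the unmoved points, have codimension at least $2$ in the sphere. Starting from almost any point of that open set, the first word therefore avoids collisions and ends near $Y'$. The same plan works for nearby data, and compactness gives uniform constants. ∎

We call such a sequence of rotations a *move*.

**Lemma 9.** *Take $\delta$, $\Gamma$ and $r_0$ sufficiently small, in that order. Then there is $C$ with the following property. Suppose the centres are $r_0$-separated and*
$$\|\Theta\|_{-2}\le\delta,\qquad\|\mu-\rho-\mathcal L\Theta\|_{-4}\le\delta^2.$$
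*There is a plan of at most $C$ stages, each consisting of moves with uniform constants in discs at least $10$ apart, such that:*

- *each move changes $\mu$ by $\mathcal L\vartheta$, with $\vartheta$ supported in its disc and $\|\vartheta\|_{-2}\le C$;*
- *the final centres are $2r_0$-separated;*
- *$\|\Theta+\sum\vartheta\|_{-2}\le\delta/2$.*

*Proof.* Let $\chi\in C_c^\infty(B_2)$, with $0\le\chi\le\frac12$ and $\chi=\frac12$ on $B_1$. Fix $C_0$ and $\eta_2>0$. We claim that, for small enough parameters and $\|\Theta\|_{-2}\le C_0\delta$, there is a move with
$$\|\vartheta+\chi\Theta\|_{-2}\le\eta_2\delta.\tag{6.1}$$

Since $\|\mu-\rho\|_{-4}\le C\delta$, every unit disc contains between $c/\Gamma$ and $C/\Gamma$ centres. Also, the variance of $\mu|_{B_3}$ is bounded below.

The commutator $[\mathcal L,\chi]\Theta$ is $O(\delta)$ in $H^{-3}$. Mollify it at a small scale $\varsigma$ and write the result as $f\rho$. Then $\|f\|_{C^4}\le C_\varsigma\delta$, and the mollification error is $O(\varsigma\delta)$ in $H^{-4}$. The measure
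$$\tilde\mu=(1-\chi-f)\mu+\chi\rho$$
is nonnegative and equals $\mu$ outside $B_3$. In $H^{-4}$ it satisfies
$$\tilde\mu-\mu=-\chi(\mu-\rho)-f\rho-f(\mu-\rho)=-\mathcal L(\chi\Theta)+O(\varsigma\delta+C_\varsigma\delta^2).$$
In particular, the moments of $\tilde\mu-\mu$ are $O(\varsigma\delta+C_\varsigma\delta^2)$.

Normalize $\tilde\mu|_{B_3}$ to have the mass of $\mu|_{B_3}$. Approximate it by point masses $2\Gamma$, with an $H^{-4}$ error that tends to $0$ with $\Gamma$. A small translation and dilation restore the remaining moments exactly. A further small perturbation with the same moments puts the new points at distance at least $3r_0$ from each other and from all other centres. By compactness, $r_0$ depends only on $\Gamma$ and the allowed error. Lemma 8 and (S2) now give (6.1), if $\varsigma$ is chosen before $\delta$.

Cover the torus by unit discs with bounded overlap, and apply the claim to each in turn, updating $\Theta$ after each move. Up to the errors in (6.1), one sweep multiplies $\Theta$ by a function $P=\prod(1-\chi)$ with $0\le P\le\frac12$ and $\|P\|_{C^2}\le C$. Since $\|P^j\|_{C^2}\le Cj^22^{-j}$, a fixed number of sweeps reduces the norm by a factor $4$. This fixes $C_0$. Then take $\eta_2$ small.

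Every centre takes part in some move, which gives the final separation. Finally, colour the moves of each sweep with boundedly many colours so that discs of the same colour are at least $10$ apart. These colours are the stages. The ordering does not affect the estimate, because each $\vartheta$ is supported in a disc of radius $5$. ∎

**Pushes and strokes.** A *push* on two weak vortices $a,b$, driven by the dipole of molecule $m$, is the flow
$$\dot y_b=i\mathbf n,\qquad\dot y_a=-i\mathbf n,\qquad\dot E_m=-\Gamma\,\mathbf n\cdot(W_b-W_a).$$
By (5.2), a flight in either direction is one Euler step of this flow, of length $2d/k$. A push within a molecule rotates it about its centre. It reaches any orientation in length $O(\sigma)$ and changes $E_m$ by $O(\sigma)$.

A *stroke* on two molecules $m,m'$, driven by $m$, has three parts.

1. Rotate both molecules to be perpendicular to $Y_{m'}-Y_m$. Each has two such orientations. Let $a\in m$ and $b\in m'$ be their unoccupied weak vortices.
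2. Make $[y_a,y_b]$ clear by rotating the other molecules near it. Set a molecule parallel to the segment if its centre is at least $\sigma/4$ from the line, and perpendicular otherwise.
3. Bring the dipole of $m$ to $a$, push $(a,b)$ for length $\sigma/100$, and return the dipole to its home.

A stroke has the following effects.

- The centres $Y_{m'}$ and $Y_m$ move by $\pm\frac\sigma{200}i\mathbf n+O(\sigma^2)$.
- Each of $l_m,l_{m'}$ changes by $\pm\frac\sigma{100}+O(\sigma^2)$. The two signs can be chosen independently in part 1.
- The driving dipole gains the energy
$$\Delta E_m=\frac{\Gamma^2}{2\pi}\,\Delta\log(l_ml_{m'})+O(\sigma),\tag{6.2}$$
and the other energies change by $O(\sigma)$. This holds because the partners of $a$ and $b$ give the only contribution to $W_b-W_a$ that is unbounded as $\sigma\to0$.

Call a stroke *regulating* if its signs move both lengths toward $2\sigma$. We draw two conclusions.

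**(K1)** A move can be realized, up to $O(\sigma)$, by $O(1/\sigma)$ regulating strokes. The total push length is bounded independently of $\sigma$. So are the changes in all $E_m$, because (6.2) telescopes along each pair rotation.

**(K2)** Any amount of energy $\phi$ can be transferred from $E_m$ to $E_{m'}$, up to $O(1)$, by $O(1+|\phi|)$ strokes, if $\sigma$ is small depending on $\phi$. To do this, lengthen both molecules by a stroke driven by $m'$, shorten both by a stroke driven by $m$, and repeat. Centres change by $O_\phi(\sigma)$ and lengths by $O_\phi(\sigma^2)$.

## 7. Feedback and proof of Proposition 3

Fix $\delta,\Gamma,r_0$ as in Lemma 9, with $\Gamma\ll\delta$ and $r_0\ll\sqrt\Gamma$. A constant is *basic* if it depends only on these and $\beta$. The remaining parameters are chosen in the order
$$M\ \text{large},\qquad\sigma\ \text{small},\qquad\gamma\ \text{large},\qquad d\ \text{small},\qquad L_0\ \text{large}.$$
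In this section $C$ and $O(1)$ are basic, and $o(1)$ can be made arbitrarily small by these choices.

We prescribe the partition $\pi_m$ of Lemma 6 one round in advance, by transporting with $v$ a partition of unity adapted to the current centres. It is thus already defined on the interval involved in readiness.

### 7.1 The conserved quantities

Let $u=u[z(t)]$ and $w=u-v$. Put
$$r=w\otimes w-\tfrac12|w|^2I+R'-R,\qquad\mathcal P=p_u-p_v+\tfrac12|w|^2.$$
Subtracting the equations of the two subsolutions gives
$$D_t\operatorname{curl}w+w\cdot\nabla\operatorname{curl}v+\mathcal Lr=0,\tag{7.1}$$
$$D_t\big(\tfrac12|w|^2-\kappa\big)+r:\nabla v-w\cdot\operatorname{div}R+\operatorname{div}(\mathcal Pw+R'w+\varphi'-\varphi)=0.\tag{7.2}$$
The dissipation cancels in (7.2).

Suppose that $\operatorname{curl}w=\mathcal L\Theta$ with $\|\Theta\|_{-2}\le C$, and that each dipole is parked at its own molecule. Let $\chi_m$ be a smooth partition of unity, with basic bounds on derivatives and supports, such that $\chi_m=1$ on a disc of basic radius about $Y_m$. Define
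$$Q=\tfrac12|w|^2-\kappa-\Theta:\nabla v,\qquad q_m=\langle Q,\chi_m\rangle-E_m^*.$$
We will start with $E_m=0$, and we choose the constants $E_m^*$ so that $q_m=0$ initially. Then
$$q_m=E_m+O(1).\tag{7.3}$$
To see this, note that near $Y_m$ the field $w$ is a bounded field plus the planar velocity of the four patches, and the latter is $O(1)$ in $L^1$. Up to $O(1)$, its local energy is the sum of fixed self-energies and the four-vortex Hamiltonian. That Hamiltonian is a constant plus $E_m-\frac{\Gamma^2}{2\pi}\log(l_m/\sigma)+o(1)$.

A *flow of size $M$* is an antisymmetric array $\phi_{mm'}$, bounded by $M$, that vanishes when $|Y_m-Y_{m'}|>M$. Its divergence is $(\operatorname{div}\phi)_m=\sum_{m'}\phi_{mm'}$. A state is *good* if:

- **(G1)** it is ready, each dipole is parked at its own molecule, the centres are $r_0$-separated, and $|l_m-2\sigma|\le\sigma/2$;
- **(G2)** $\operatorname{curl}w=\mathcal L\Theta$ with $\|\Theta\|_{-2}\le\delta$;
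- **(G3)** $q$ is the divergence of a flow of size $M$.

The identities in (G2) and (G3) are exact. This is what prevents errors from accumulating at large scales.

### 7.2 One stage

Consider a planned stage of strokes in *active discs* of basic radius that are at least $10$ apart. Assume that the total push length in each disc is at most $C$, that the centres stay $1/C$-separated, and that the lengths stay in $[1.4\sigma,2.6\sigma]$. Assume also that the planned energies stay bounded by a constant depending only on $M$ and basic constants.

We execute each push by shuttling a dipole back and forth, with one flight at a time in each disc and a turn before each flight when needed. The stage then lasts at most $C\gamma^{-2}$. Let $X$ be the flow map of $v$ over the stage. Locally it is $O(\gamma^{-2})$-close to a translation, in every $C^j$.

**Lemma 10.** *Suppose the initial state is ready and $\operatorname{curl}w=\mathcal L\Theta_0$ with $\|\Theta_0\|_{-2}\le C$. Suppose the plan changes $\mu$ in each active disc by $\mathcal L\vartheta+o(1)$, where $\vartheta$ is supported in that disc and $\|\vartheta\|_{-2}\le C$. Then the stage can be executed, and at its end:*

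*(a) the weak vortices are at the $X$-images of their planned positions, and the $E_m$ have their planned values, up to $O_{M,\sigma}(1/\gamma)$;*

*(b) $\operatorname{curl}w=\mathcal L\Theta_1$ with $\|\Theta_1-(\Theta_0+\sum\vartheta)\circ X^{-1}\|_{-2}=o(1)$;*

*(c) $\Delta q$ is the divergence of a flow of basic size, plus a term that is supported in slightly enlarged active discs and has sum zero in each.*

*Proof.* **(a)** Along the solution, define $\Theta$ by
$$D_t\Theta+\mathcal B\Theta+r=0,\tag{7.4}$$
with initial value $\Theta_0$. By (3.2) and (7.1), $\mathcal L\Theta$ and $\operatorname{curl}w$ solve the same linear equation with the same data. So they agree.

Locally, $w$ is the planar velocity of a vorticity of total variation at most $C\gamma$, plus a field bounded by $C(1+\|\Theta\|_{-2})$. The traceless part of $w\otimes w$ is encoded by the complex square $\bar w^2$. By Delort's cancellation [12], the function
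$$\frac1{(x-y)(x-y')}=\frac1{y-y'}\Big(\frac1{x-y}-\frac1{x-y'}\Big)$$
is locally bounded in $H^{-2}_x$, uniformly in $y\neq y'$. Indeed, its pairing with a test function is a difference quotient of the Cauchy transform of that function. Therefore
$$\|r\|_{-2}\le C(\gamma^2+\|\Theta\|_{-2}^2).$$
Since the stage lasts at most $C\gamma^{-2}$, equation (7.4) gives $\|\Theta\|_{-2}\le C$ throughout.

It follows that $|U-v|+|\nabla U|\le C$. Thus (A2) holds with a basic constant at the start of every round, and Lemma 7 applies inductively. It produces Euler steps of length $2d/k$, with errors $O(d)$ whose constant is independent of $\gamma$. There are $O(1/(\gamma d))$ rounds, so the discrete Gronwall inequality gives (a). The number of extra flights that bring dipoles to and from their work is independent of $d$, and their effect is negligible.

**(b)** Enlarge the radius of each active disc by between $1$ and $2$, so that its boundary stays $10r_1$ away from all centres. By pigeonholing, this is possible for a basic $r_1$ much smaller than the separation of the centres. Surround each remaining molecule by a disc of radius $r_1$. Call all these discs *bad*, and transport them with $v$. Outside the bad discs, $w$ and its derivatives are $O(1)$, and so is $r$.

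Integrating (7.4) shows that, at the end of the stage,
$$\Theta=\Theta_0\circ X^{-1}+\sum_B\vartheta_B+O(\gamma^{-2}),$$
where each $\vartheta_B$ is supported in the bad disc $B$.

Now apply $\mathcal L$. We have $\operatorname{curl}w=\mu-\rho+o(1)$ and $D_t\rho=-\mathcal LR=O(1)$. Together with (a), this gives
$$\mathcal L\vartheta_B=\mathcal L(\vartheta\circ X^{-1})+o(1)\quad\text{in }H^{-4},$$
where $\vartheta$ is the planned tensor in $B$, or zero if $B$ is inactive. The error here is supported in $B$ and has zero moments. By (S2), we can replace $\vartheta_B$ by $\vartheta\circ X^{-1}+o(1)$ without changing $\mathcal L\vartheta_B$. This defines $\Theta_1$.

**(c)** By (7.2), (7.4) and (3.3),
$$D_tQ=\operatorname{div}(\mathcal B'\Theta-\mathcal Pw-R'w-\varphi'+\varphi).$$
For any $x_0$, with $\tilde v=v-v(x_0)$, we have
$$-\Delta\mathcal P=\operatorname{div}\operatorname{div}(\tilde v\otimes w+w\otimes\tilde v+r).$$
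Let $\bar{\mathcal P}=\eta*\mathcal P$. By (P), the local $H^{-2}$ norm of $\mathcal P-\bar{\mathcal P}(x_0)$ near $x$ is at most $C\gamma^2\langle x-x_0\rangle^{1/2}$.

Take a partition of unity $\psi_j$ subordinate to unit discs with centres $x_j$. The field $\mathcal Pw$ has the same divergence as
$$(\mathcal P-\bar{\mathcal P})w+\sum_j\big(\bar{\mathcal P}-\bar{\mathcal P}(x_j)\big)\,w[\psi_j\Theta].$$
The terms of the sum decay like $\gamma^2|x-x_j|^{-5/2}$. Hence $D_tQ=\operatorname{div}\mathsf F$, where $\mathsf F$ is locally $O(\gamma^2)$ in $H^{-3}$ outside the bad discs.

Let $\chi_B$ be a transported partition of unity with basic bounds, equal to $1$ on the $r_1$-neighbourhood of $B$. Then
$$\frac d{dt}\langle Q,\chi_B\rangle=-\sum_{B'}\langle\mathsf F,\ \chi_{B'}\nabla\chi_B-\chi_B\nabla\chi_{B'}\rangle.$$
The summands are antisymmetric in $B,B'$, and they involve $\mathsf F$ only outside the bad discs. Their time integrals are therefore $O(1)$. By (3.1), the replacement made in (b) does not change $\langle Q,\chi_B\rangle$.

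Finally, at each end of the stage,
$$\langle Q,\chi_B\rangle-\sum_{m\in B}\langle Q,\chi_m\rangle=\sum_{B'\ne B}\Big(\sum_{m\in B'}\langle Q,\chi_B\chi_m\rangle-\sum_{m\in B}\langle Q,\chi_{B'}\chi_m\rangle\Big).$$
These summands are antisymmetric too. They are $O(1)$, because the test functions vanish near every molecule. Thus $\sum_{m\in B}\Delta q_m$ is the divergence of a basic flow between the bad discs. Assigning this flow to one molecule in each disc proves (c). ∎

### 7.3 From a good state to a good state

Start from a good state. By (G3) and (7.3), the energies $E_m$ are bounded in terms of $M$.

**Correcting positions.** Execute the plan of Lemma 9, using (K1) and Lemma 10. Afterwards $\|\Theta\|_{-2}\le\delta/2+o(1)$, and the centres are $(2r_0-o(1))$-separated.

In each stage, $\Delta q_m=O(1)$ by (K1) and (7.3). A bounded array with sum zero in a bounded disc is the divergence of a bounded flow. So by (c), $q$ is now the divergence of a flow whose size is bounded in terms of $M$.

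Every unit disc contains a centre. We can therefore reroute this flow to a flow $\phi$, still bounded in terms of $M$, that joins only pairs at distance at most $5$.

**Correcting energies.** Divide all pairs at distance at most $5$ into a basic number of stages. For each pair $(m,m')$, perform one regulating stroke, and then use (K2) to transfer $\phi_{mm'}+O(1)$ from $m$ to $m'$.

Since $\sigma$ is chosen after $M$, the push length in each disc is at most $1$ and the centres move by $o(1)$. Hence Lemma 10 applies with $\vartheta=0$ and with basic constants.

In each stage, $\Delta q$ differs from the planned transfer by $O(1)$, by (7.3). The planned transfer has sum zero in each active disc. By (c), the difference is the divergence of a flow of basic size.

The planned transfers add up to $-\operatorname{div}\phi$. At the end, therefore, $q$ is the divergence of a flow of basic size, **independent of $M$**. We choose $M$ to be that size. This restores (G3).

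Condition (G2) and the separation still hold. Every molecule has had a regulating stroke, and all other net changes in its length are $o(\sigma)$. So (G1) holds as well. The cycle lasts at least one round, and repeating it defines the solution for all $t\ge0$.

### 7.4 The initial state

Cut $\mathbb T_L$ into strips, and the strips into rectangles $\mathcal R$, with sides comparable to $\sqrt\Gamma$ and $\int_{\mathcal R}\rho(\cdot,0)=4\Gamma$. In each rectangle place two centres $c_{\mathcal R}\pm t_{\mathcal R}e_{\mathcal R}$. Here $c_{\mathcal R}$ is the barycentre of $\rho1_{\mathcal R}$, $t_{\mathcal R}^2$ is its variance, and $e_{\mathcal R}$ is a unit vector along a diagonal. Since $\rho$ is nearly constant on $\mathcal R$, these points lie well inside it. They are thus $2r_0$-separated.

These two point masses have the same moments as $\rho1_{\mathcal R}$. Applying (S2), rescaled, in each rectangle gives $\mu-\rho=\mathcal L\Theta$ with $\|\Theta\|_{-2}\le C'\Gamma$, where $C'$ is independent of $\delta$ and $\Gamma$. In particular (A2) holds, and by Lemma 5 it persists under the small changes made next.

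Give each molecule the positions $y=Y_m\pm\sigma$. Park its dipole at one of them, with $\mathsf s=\mathsf e=\theta=0$ and $\mathsf u=\mathsf p_m$. The patches in $\mathcal R$ have exactly the right mass and first moments, because $\Gamma z_a+\gamma(z_+-z_-)=\Gamma y_a$.

Their second moment about $c_{\mathcal R}$ is $4\Gamma t_{\mathcal R}^2$ plus an error that is $o(1)$ in $C^1$, as a function of the parameters $(t_{\mathcal R})$ with the supremum norm. By the contraction principle, we can adjust the $t_{\mathcal R}$, continuously in $\mathsf p$, to make this moment exact as well. Then (S2) gives (G2).

Step 4 of Lemma 7, with every task equal to *stay*, selects $\mathsf p$ so that the state is ready. Since $q=0$ by definition, the state is good.

### 7.5 Conclusion

Take an integer $N_1\ge9N+7$. For small $d$, the controls satisfy $e^{-d^{-1/3}}\le\epsilon^{N_1}$. Lemma 6 then gives a subsolution on $\mathbb T_L\times[0,\infty)$ with dissipation $\mathcal D$ and
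$$|u-v|\le C_\gamma\epsilon^{-1},\qquad|\nabla u|\le C_\gamma\epsilon^{-2},\qquad|R'|,|\varphi'|\le\epsilon^{9N}.$$
Moreover, $u-v=w[\Theta]$ with $\|\Theta\|_{-2}\le C$ at all times, which gives the weak estimate. Proposition 3 follows with $K=\epsilon^{-3}$ and $\mathcal D_0=\epsilon^{N_1}$. This completes the proofs of Theorems 1 and 2. ∎
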